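\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tcal}{\mathcal T}
\newcommand{\bcal}{\mathcal B}
\newcommand{\acal}{\mathcal A}
\newcommand{\scal}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Control of eigenfunctions in variable curvature]{Control of eigenfunctions in variable curvature: geodesic flows with a dominant direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

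\begin{abstract}
We prove a non-concentration theorem for the Laplace eigenfunctions of a closed Riemannian manifold whose geodesic flow has a single direction of fastest expansion. A closed invariant set which contains no complete fast stable or fast unstable leaf carries at most half of the Lyapunov-weighted mass of any quantum limit. Consequently, eigenfunctions have mass bounded below on every open set that meets the geodesics of each fast leaf. The hypothesis is $C^2$ open. In particular, the lower bounds of Athreya, Dyatlov and Miller for complex hyperbolic manifolds persist under all small perturbations of the metric. Full support of quantum limits follows whenever the fast foliation is minimal. The proof propagates wave packets only for bounded times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq2$, with Laplacian $\Delta$, and let $G^t$ be its homogeneous geodesic flow. We consider eigenfunctions, and more generally sequences of quasimodes
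\begin{equation}\label{QM}
\|u_j\|_{L^2}=1,\qquad \|(\sqrt{-\Delta}-\lambda_j)u_j\|_{L^2}=o\Big(\frac1{\log\lambda_j}\Big),\qquad \lambda_j\to\infty .
\end{equation}
By a \emph{quantum limit} we mean a measure $\mu$ such that, for some sequence \eqref{QM},
\[
\langle \Op_{h_j}(a)u_j,u_j\rangle\to\int a\,d\mu,\qquad a\in C_0^\infty(T^*M),\quad h_j=\lambda_j^{-1}.
\]
It is a $G^t$-invariant probability measure on $S^*M$.

On surfaces with Anosov geodesic flow, Dyatlov, Jin and Nonnenmacher \cite{DJ18,DJN22} proved that every quantum limit has full support, so that eigenfunctions have mass bounded below on every non-empty open set. It is an open problem to extend this theorem to variable curvature in higher dimensions. The published extensions known to us, due to Athreya--Dyatlov--Miller \cite{ADM} and Kim--Miller \cite{KM}, concern locally symmetric spaces. In this article we treat an open class of metrics of variable curvature.

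\begin{definition}\label{DOM}
The geodesic flow has a \emph{dominant direction} if there is a continuous invariant splitting
\[
T(S^*M)=E^+\oplus E^0\oplus E^-,\qquad \dim E^\pm=1,
\]
with the flow direction contained in $E^0$, and there are $C,c>0$ such that
\begin{equation}\label{DOMEQ}
\|DG^{\pm t}|_{E_z^0\oplus E_z^\mp}\|\leq Ce^{-ct}\,\|DG^{\pm t}|_{E_z^\pm}\|,\qquad z\in S^*M,\quad t\geq0 .
\end{equation}
\end{definition}

The line fields $E^\pm$ are then H\"older continuous and uniquely integrable \cite{BP74,HPS}. Their maximal integral curves are the \emph{fast unstable} and \emph{fast stable leaves}, and we denote the two foliations by $W^\pm$. Given an invariant probability measure $\mu$, the top Lyapunov exponent
\[
\chi^*(z)=\lim_{t\to\infty}\frac1t\log\|DG^t|_{E^+_z}\|\geq c
\]
exists $\mu$-almost everywhere. We define the \emph{Lyapunov-weighted measure}
\[
\hat\mu=\frac{\chi^*\mu}{\int\chi^*\,d\mu}.
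\]
It is bounded above and below by constant multiples of $\mu$. Our main result is the following.

\begin{theorem}\label{main}
Assume that the geodesic flow of $(M,g)$ has a dominant direction. Let $K^+,K^-\subset S^*M$ be closed invariant sets such that $K^+$ contains no complete leaf of $W^+$ and $K^-$ contains no complete leaf of $W^-$. Then every quantum limit $\mu$ satisfies
\begin{equation}\label{MAINEQ}
\hat\mu(K^+)+\hat\mu(K^-)\leq1 .
\end{equation}
In particular, a closed invariant set containing no leaf of either foliation has $\hat\mu$-measure at most $\frac12$, and the support of $\mu$ contains a complete fast leaf.
\end{theorem}

Some comments on the hypotheses and the conclusion are in order. Nothing is assumed about $E^0$ except \eqref{DOMEQ}. The flow need not be Anosov, and there is no bunching condition and no smoothness assumption on any foliation. The width in \eqref{QM} cannot be relaxed to $O(1/\log\lambda)$, since such quasimodes can concentrate entirely on a hyperbolic closed geodesic of a surface \cite{EN17}.

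The theorem does not settle the full support problem for all negatively curved manifolds. For flows with a dominant direction, it reduces that problem to a question in classical dynamics: is the flow-out of every fast leaf dense? We do not answer this question for general metrics. The corollaries below do not depend on the answer.

\subsection{Lower bounds on open sets}

For an open set $\Omega\subset M$, let $K_\Omega\subset S^*M$ be the closed invariant set of covectors whose geodesics never enter $\Omega$.

\begin{corollary}\label{CONTROL}
Assume that the geodesic flow has a dominant direction and that $K_\Omega$ contains no complete leaf of $W^+$. Then there are $C,\lambda_0$ such that
\begin{equation}\label{CONTROLEQ}
\|u\|_{L^2(M)}\leq C\|u\|_{L^2(\Omega)}+C\log\lambda\;\|(\sqrt{-\Delta}-\lambda)u\|_{L^2(M)}
\end{equation}
for all $\lambda\geq\lambda_0$ and $u\in H^1(M)$. Moreover, there is $c_\Omega>0$ such that $\|\varphi\|_{L^2(\Omega)}\geq c_\Omega\|\varphi\|_{L^2(M)}$ for every eigenfunction $\varphi$.
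\end{corollary}

Both hypotheses are stable under perturbation of $g$, which gives the following examples.

\begin{corollary}\label{CH}
Let $(M,g_0)$ be a closed complex hyperbolic manifold. Let $\Omega$ be an open set which meets every compact immersed totally geodesic complex submanifold of positive dimension, including $M$ itself. Then the conclusions of Corollary \ref{CONTROL} hold for every smooth metric in a $C^2$ neighborhood of $g_0$.
\end{corollary}

The neighborhood depends on $\Omega$. Some complex hyperbolic manifolds, for instance the arithmetic surfaces arising from division algebras of degree three, have no proper submanifolds of this kind. On these, $\Omega$ may be any non-empty open set.

\subsection{Horseshoes and totally geodesic submanifolds}

The flow-out of a fast leaf is a surface, so a set of topological dimension one contains no fast leaf. Neither does a submanifold to which $E^\pm$ are nowhere tangent. Theorem \ref{main} therefore has the following immediate consequence.

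\begin{corollary}\label{SCAR}
Assume that the geodesic flow has a dominant direction. Every quantum limit satisfies $\hat\mu(K)\leq\frac12$ in each of the following cases.
\begin{enumerate}
\item[(i)] $K$ is a closed invariant set of topological dimension one, such as a horseshoe.
\item[(ii)] $K=S^*H$, where $H\subset M$ is a closed totally geodesic submanifold and $E^\pm$ are nowhere tangent to $S^*H$.
\end{enumerate}
\end{corollary}

There is no restriction in (i) on the entropy or the Hausdorff dimension of $K$. Case (ii) includes the totally real, totally geodesic submanifolds of a complex hyperbolic manifold, for every nearby metric in which they remain totally geodesic.

\subsection{Comparison to surfaces and locally symmetric spaces}

When $n=2$ and the flow is Anosov, $W^\pm$ are the horocycle foliations, and Corollary \ref{CONTROL} is a theorem of \cite{DJN22}. When $g=g_0$, the eigenfunction bound of Corollary \ref{CH} is due to \cite{ADM}. The observation that a single fastest direction permits the use of a one-dimensional uncertainty principle in higher dimensions is due to Dyatlov--J\'ez\'equel \cite{DJe24}, for linear maps of tori, and is also the basis of \cite{ADM}. We use it too.

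The proofs in \cite{DJ18,DJN22,ADM} propagate operators for logarithmically long times. In \cite{ADM} this relies on the homogeneous structure. In \cite{DJN22} it relies on the regularity of the weak foliations of an Anosov surface. For a perturbation of a complex hyperbolic metric, the invariant bundles are in general only H\"older continuous. We avoid the difficulty by replacing the long quantum evolution with a classical Markov chain.

\subsection{Outline of the proof of Theorem \ref{main}}

Let $h=\lambda^{-1}$, and let $m_h$ be the Husimi measure of the quasimode. It is invariant under a fixed time step of the flow, up to a transport of mass over distances $O(\sqrt h)$. By Kantorovich duality, it is therefore the marginal of a stationary random pseudo-orbit with jumps of that size (Lemma \ref{CHAIN}). Domination implies that a true orbit follows this pseudo-orbit until lengths of order $\sqrt h$ have been expanded to order one.

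Let $\Gamma^+$ be the set of points whose forward orbit is near $K^+$ at about that time, and let $\Gamma^-$ be its backward analogue. Stationarity shows that $\Gamma^\pm$ carries weighted mass at least $\hat\mu(K^\pm)$, up to a small error, when measured with suitably squeezed wave packets (Proposition \ref{MASS}).

After a blow-up by $h^{-1/2}$, the set $\Gamma^+$ has porous projection to one coordinate, and $\Gamma^-$ has porous projection to the conjugate coordinate (Proposition \ref{POROUS}). The fractal uncertainty principle of Bourgain--Dyatlov \cite{BD18} then makes the two localizations almost orthogonal (Proposition \ref{ORTH}). Their masses thus add up to at most one.

\subsection{Background, related results and problems}

Rudnick and Sarnak \cite{RS94} conjectured that in negative curvature the Liouville measure is the only quantum limit of eigenfunctions. A recent survey is \cite{N26}. The entropy bounds of Anantharaman \cite{A08} and Anantharaman--Nonnenmacher \cite{AN07} hold in all dimensions, but they do not exclude concentration on invariant sets of large entropy, such as $K_\Omega$ for small $\Omega$. The constant $\frac12$ appeared in the work of Faure--Nonnenmacher \cite{FN04} on scars of cat maps. The use of a special flow to handle an Ehrenfest time that depends on the orbit is due to Rivi\`ere \cite{R10}. Estimates comparing Husimi measures with classical transport in Wasserstein distances were developed by Golse--Paul \cite{GP17}.

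Two problems are left open.

\subsubsection{Minimality}
Suppose that $(M,g_0)$ has no proper compact totally geodesic complex submanifolds of positive dimension. Is the flow-out of every fast leaf dense for every $g$ near $g_0$? If so, the neighborhood in Corollary \ref{CH} can be chosen independently of $\Omega$.

\subsubsection{Flows without a dominant direction}
For an Anosov geodesic flow, $E^+$ determines a line field on $S^{n-1}$, so $n$ must be even. Without domination, the most expanded directions of the past and of the future may be symplectically orthogonal, and our argument gives no information.

\section{Geodesic geometry}

\subsection{Model examples}\label{EXAMPLES}

Definition \ref{DOM} is equivalent to a cone condition. Hence it is open for the $C^2$ topology on metrics, and $E^\pm$ depend continuously on the metric \cite{HPS}. It holds in the following cases.

\begin{itemize}
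\item Surfaces with Anosov geodesic flow.
\item Complex hyperbolic manifolds and their $C^2$ small perturbations. With curvature normalized to lie in $[-4,-1]$, the lines $E^\pm$ correspond to the Jacobi fields $e^{\pm2t}J\dot\gamma$, and the remaining exponents are $0$ and $\pm1$.
\item The partially hyperbolic, non-Anosov deformations of complex hyperbolic metrics constructed by Carneiro--Pujals \cite{CP14}.
\end{itemize}

\subsection{An adapted metric}

We work on the compact invariant set
\[
\Sigma=\{(x,\xi)\in T^*M:\tfrac12\leq|\xi|\leq2\},
\]
with symplectic form $\omega$ and symplectic volume $dz$. Since $G^t$ commutes with dilations, the splitting extends to $\Sigma$ if we add the radial direction to $E^0$. Then \eqref{DOMEQ} holds on $\Sigma$.

\begin{lemma}\label{SYMP}
We have $\omega(E^\pm,E^0)=0$ and $\omega(E^+,E^-)\neq0$.
\end{lemma}

\begin{proof}
By \eqref{DOMEQ}, for $t\geq0$,
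\[
\|DG^t_z\|\asymp\|DG^t|_{E^+_z}\|,\qquad \|(DG^t_z)^{-1}\|\asymp\|DG^t|_{E^-_z}\|^{-1}.
\]
The two left sides are comparable because $DG^t_z$ is symplectic. Hence, for unit vectors $v\in E^-_z$ and $w\in E^0_z$,
\[
|\omega(v,w)|=|\omega(DG^tv,DG^tw)|\leq Ce^{-ct}.
\]
Let $t\to\infty$. Reversing time gives $\omega(E^+,E^0)=0$. The last assertion follows since $\omega$ is non-degenerate.
\end{proof}

Choose a H\"older continuous Riemannian metric on $\Sigma$ for which $E^+,E^0,E^-$ are orthogonal and $|\omega(e^+,e^-)|=1$ for unit vectors $e^\pm\in E^\pm$. Let $d$ be its length distance. Fix $t_0$ so large that $F=G^{t_0}$ satisfies
\begin{equation}\label{HALF}
\|DF^{\pm1}|_{E^0_z\oplus E^\mp_z}\|\leq\tfrac12\|DF^{\pm1}|_{E^\pm_z}\|,\qquad \|DF^{\pm1}|_{E^\pm_z}\|\geq2 .
\end{equation}
Put
\[
\chi(z)=\log\|DF|_{E^+_z}\|,\qquad \Lambda_k^\pm(z)=\|DF^{\pm k}|_{E^\pm_z}\|,\quad k\geq0 .
\]
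Then $\|DF_z\|=e^{\chi(z)}$ and $\chi$ is H\"older continuous. Thus, for some $C_0$ and $\alpha\in(0,1]$,
\begin{equation}\label{LIP}
|\chi(z)-\chi(y)|\leq C_0d(z,y)^\alpha,\qquad d(Fz,Fy)\leq e^{\chi(z)+C_0d(z,y)^\alpha}d(z,y).
\end{equation}
By the ergodic theorem, for every invariant Borel set $K$,
\begin{equation}\label{WEIGHT}
\hat\mu(K)=\int_K\chi\,d\mu\Big/\int\chi\,d\mu .
\end{equation}

The normalization of $e^\pm$ gives $\Lambda_1^-=e^{\chi\circ F^{-1}}$. Every statement below about $(F,E^+,K^+,\chi)$ thus has a time-reversed version for $(F^{-1},E^-,K^-,\chi\circ F^{-1})$, with the same proof.

\subsection{Pseudo-orbits}

\begin{lemma}\label{TRACK}
There is $\delta_0>0$ with the following property. Given $y,z_0,\dots,z_k\in\Sigma$, put
\[
L_j=\exp\sum_{i<j}\chi(z_i),\qquad \eta=d(y,z_0)+\sum_{j=1}^k\frac{d(Fz_{j-1},z_j)}{L_j}.
\]
If $L_k\eta\leq\delta_0$, then for $0\leq j\leq k$,
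\[
d(F^jy,z_j)\leq2L_j\eta,\qquad \tfrac12\leq\Lambda_j^+(y)/L_j\leq2 .
\]
\end{lemma}

\begin{proof}
Since $L_j\leq2^{j-k}L_k$, we can choose $\delta_0$ so that
\begin{equation}\label{GEOMSUM}
\sum_{j\leq k}C_0(2L_j\eta)^\alpha\leq\frac{C_0(2\delta_0)^\alpha}{1-2^{-\alpha}}\leq\log2 .
\end{equation}
Let $d_j=d(F^jy,z_j)$. By \eqref{LIP},
\[
\frac{d_{j+1}}{L_{j+1}}\leq e^{C_0d_j^\alpha}\,\frac{d_j}{L_j}+\frac{d(Fz_j,z_{j+1})}{L_{j+1}} .
\]
If $d_i\leq2L_i\eta$ for all $i\leq j$, iterating this inequality and using \eqref{GEOMSUM} gives $d_{j+1}\leq2L_{j+1}\eta$. This proves the first claim by induction. The second follows from the first, \eqref{LIP} and \eqref{GEOMSUM}.
\end{proof}

\subsection{Porosity at the scale $\sqrt h$}

Let $K^\pm$ be as in Theorem \ref{main}. We may assume that both are non-empty. There are $\ell,\rho>0$ such that
\begin{equation}\label{ESCAPE}
\text{every $W^\pm$-arc of length $\ell$ in $\Sigma$ contains a point at distance $\geq3\rho$ from $K^\pm$.}
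\end{equation}
Otherwise there would be longer and longer arcs in smaller and smaller neighborhoods of $K^\pm$. By the Arzel\`a--Ascoli theorem and unique integrability, they would converge along a subsequence to a complete leaf in $K^\pm$.

For $N\geq1$, define the Borel sets
\begin{equation}\label{GAMMA}
\Gamma^\pm_{h,N}=\big\{z\in\Sigma:\ d(F^{\pm k}z,K^\pm)\leq\rho\ \text{ whenever }\ N^{-1}\leq\sqrt h\,\Lambda^\pm_k(z)\leq N\big\}.
\end{equation}

Let $\kappa_z$ be the exponential map at $z$ of the Sasaki metric of $T^*M$. By Lemma \ref{SYMP}, the tangent space at $z$ has linear symplectic coordinates $(x,\xi)\in\R^{2n}$ in which $\partial_{x_1}\in E^+_z$ and $\partial_{\xi_1}\in E^-_z$ are unit vectors and $E^0_z=\{x_1=\xi_1=0\}$.

Recall that $A\subset\R$ is \emph{$\nu$-porous on scales $r_0$ to $r_1$} if every interval $I$ with $r_0\leq|I|\leq r_1$ contains an interval of length $\nu|I|$ disjoint from $A$.

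\begin{proposition}\label{POROUS}
There are $\nu\in(0,1)$ and $C_1\geq1$ with the following property. Given $N\geq C_1$ and $R\geq1$, for all sufficiently small $h$ and all $z\in\Sigma$, the sets
\begin{align*}
A^+&=\{x_1(w):\ |w|\leq R,\ \kappa_z(\sqrt h\,w)\in\Gamma^+_{h,N}\},\\
A^-&=\{\xi_1(w):\ |w|\leq R,\ \kappa_z(\sqrt h\,w)\in\Gamma^-_{h,N}\}
\end{align*}
are $\nu$-porous on scales $C_1/N$ to $N/C_1$.
\end{proposition}

\begin{proof}
By time reversal it suffices to treat $A^+$. Put
\begin{gather*}
\ell'=\ell e^{\max\chi},\qquad D=\exp\frac{C_0\ell'^{\,\alpha}}{2^\alpha-1},\\
C_1=3D\max(\ell',\ell^{-1}),\qquad \nu=\min\Big(\frac12,\frac{\rho}{D\ell'}\Big).
\end{gather*}
Let $I$ be an interval of length $r\in[C_1/N,N/C_1]$. We may assume that $I$ meets $A^+$, so that $I\subset[-R-N,R+N]$. Parametrize the leaf $W^+(z)$ by $\gamma(s)$, with $\gamma(0)=z$ and speed $\sqrt h$, in the direction $\partial_{x_1}$. Since $E^+$ is continuous,
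\begin{equation}\label{LEAF}
\gamma(s)=\kappa_z\big(\sqrt h\,s\,\partial_{x_1}+o(\sqrt h)\big),\qquad s\in I,
\end{equation}
uniformly in $z$.

We first find a hole along the leaf. Let $k$ be the first integer for which $F^k\gamma(I)$ has length at least $\ell$. This length is at most $\ell'$, and $k\to\infty$ uniformly as $h\to0$. For $j\leq k$ the arc $F^j\gamma(I)$ has length at most $2^{j-k}\ell'$. By \eqref{LIP}, $\Lambda_k^+$ therefore varies by at most a factor $D$ on $\gamma(I)$. It follows that
\begin{equation}\label{SIZE}
\frac3N\leq\frac{\ell}{Dr}\leq\sqrt h\,\Lambda_k^+(\gamma(s))\leq\frac{D\ell'}{r}\leq\frac N3,\qquad s\in I .
\end{equation}
By \eqref{ESCAPE}, there is $s_0\in I$ with $d(F^k\gamma(s_0),K^+)\geq3\rho$. Let $J\subset I$ be an interval of length $\nu r$ containing $s_0$. By \eqref{SIZE} the arc $F^k\gamma(J)$ has length at most $\rho$, so
\begin{equation}\label{HOLE}
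d(F^k\gamma(s),K^+)\geq2\rho,\qquad s\in J .
\end{equation}

We now show that $J\cap A^+=\emptyset$. Let $y=\kappa_z(\sqrt h\,w)\in\Sigma$ with $|w|\leq R$ and $s=x_1(w)\in J$, and let $y'=\gamma(s)$. The vector $w-s\,\partial_{x_1}$ lies in $E^0_z\oplus E^-_z$ and has norm at most $R$. For any fixed $k_0$, the differentiability of $F^{k_0}$, together with \eqref{HALF} and \eqref{LEAF}, gives
\[
d(F^{k_0}y,F^{k_0}y')\leq\big(CR\,2^{-k_0}+o(1)\big)\sqrt h\,\Lambda^+_{k_0}(y'),\qquad \frac{\Lambda^+_{k_0}(y)}{\Lambda^+_{k_0}(y')}=1+o(1),
\]
with $C$ independent of $k_0$.

Apply Lemma \ref{TRACK} to the point $F^{k_0}y$ and the true orbit $F^{k_0}y',\dots,F^ky'$. By \eqref{SIZE}, the product $L_{k-k_0}\eta$ in that lemma is at most $(CR\,2^{-k_0}+o(1))N$. Choose $k_0$ large and then $h$ small, so that this is less than $\min(\delta_0,\rho/2)$. We obtain
\[
d(F^ky,F^ky')<\rho,\qquad \tfrac13\leq\Lambda_k^+(y)/\Lambda^+_k(y')\leq3 .
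\]
By \eqref{SIZE} and \eqref{HOLE}, $N^{-1}\leq\sqrt h\,\Lambda_k^+(y)\leq N$ and $d(F^ky,K^+)>\rho$. Hence $y\notin\Gamma^+_{h,N}$.
\end{proof}

\section{The Husimi measure and its pseudo-orbits}

\subsection{Wave packets}

Let $U(t)=e^{-it\sqrt{-\Delta}}$. For $z=(x,\xi)\in T^*M$, define the Gaussian wave packet
\begin{equation}\label{PACKET}
e_z(\exp_xv)=(\pi h)^{-n/4}\,\beta(|v|)\,e^{i\langle\xi,v\rangle/h-|v|^2/2h},
\end{equation}
where the cutoff $\beta$ equals one near zero and is supported below the injectivity radius. For $t\in\R$ and $z\in\Sigma$, put
\[
e_z^t=U(-t)e_{G^tz},\qquad \tcal_tu(z)=(2\pi h)^{-n/2}\langle u,e^t_z\rangle .
\]
Thus $e_z^t$ is a squeezed packet centered at $z$, and $\tcal_t:L^2(M)\to L^2(\Sigma)$. We denote by $\varrho(w)$, $w\in\R^{2n}$, the unitary phase space translations on $L^2(\R^n)$.

The following facts are standard. Their derivation is recalled in the Appendix.

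\begin{lemma}\label{WP}
Fix $s,t\in\R$ and $R\geq1$. As $h=\lambda^{-1}\to0$, the following hold.
\begin{enumerate}
\item[(i)] $\|\tcal_t\|\leq1+O(h^{1/2})$. If $u$ lies in the spectral subspace of $\sqrt{-\Delta}$ for $[\lambda-1,\lambda+1]$, then $\|\tcal_t^*\tcal_tu-u\|\leq Ch^{1/4}\|u\|$. If a sequence of such $u$ has quantum limit $\mu$, then $|\tcal_0u|^2dz\to\mu$ weakly.
\item[(ii)] For $z,z'\in\Sigma$,
\[
|\langle e^s_{z'},e^t_z\rangle|\leq C_{s,t}\big(1+h^{-1/2}d(z,z')\big)^{-2n-2}.
\]
\item[(iii)] Let $z\in\Sigma$. Let $\psi^t_z\in L^2(\R^n)$ be the unit Gaussian with Wigner function $\pi^{-n}\exp(-|DG^t_zw|_S^2)$, where $|\cdot|_S$ is the Sasaki norm. There are measurable unimodular functions $c_s,c_t$, depending on $z$ and $h$, such that
\[
\big\langle e^s_{\kappa_z(\sqrt hw')},\,e^t_{\kappa_z(\sqrt hw)}\big\rangle=c_s(w')\overline{c_t(w)}\,\langle\varrho(w')\psi_z^s,\varrho(w)\psi_z^t\rangle+o(1).
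\]
This holds uniformly in $z$ and in $|w|,|w'|\leq R$ for which both centers lie in $\Sigma$.
\end{enumerate}
\end{lemma}

The operator $\tcal_t\tcal_s^*$ has kernel $(2\pi h)^{-n}\langle e^s_{z'},e^t_z\rangle$. By (ii) and Schur's test, its commutator with multiplication by a function $f$ satisfies
\begin{equation}\label{COMM}
\|[f,\tcal_t\tcal_s^*]\|\leq C_{s,t}\,h^{a/2}\sup_{z\neq z'}\frac{|f(z)-f(z')|}{d(z,z')^a},\qquad 0<a\leq1 .
\end{equation}

From now on we fix a sequence \eqref{QM} with quantum limit $\mu$ and drop the index $j$. Replacing $u$ by its normalized spectral projection to $[\lambda-1,\lambda+1]$ affects neither \eqref{QM} nor $\mu$, so we assume that $u$ lies in that spectral subspace. Put
\[
\varepsilon_h=h^{1/4}+\|(\sqrt{-\Delta}-\lambda)u\|=o\Big(\frac1{\log(1/h)}\Big),\qquad dm_h=\frac{|\tcal_0u|^2\,dz}{\|\tcal_0u\|^2}.
\]
The \emph{Husimi measure} $m_h$ is a probability measure on $\Sigma$, and $m_h\to\mu$ weakly. Since $U(t)u=e^{-it\lambda}u+O_t(\varepsilon_h)$,
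\begin{equation}\label{EQUIV}
\tcal_tu=e^{-it\lambda}(\tcal_0u)\circ G^t+O_t(\varepsilon_h)\quad\text{in }L^2(\Sigma).
\end{equation}

\subsection{A stationary pseudo-orbit}

Consider the metric
\[
d_h=\min\big(h^{-1/2}d,\ \varepsilon_h^{-1}\big)
\]
on $\Sigma$.

\begin{lemma}\label{CHAIN}
For each $h$ there is a stationary random sequence $(z_k)_{k\in\Z}$ in $\Sigma$ such that each $z_k$ has law $m_h$ and
\begin{equation}\label{JUMP}
\E\,d_h(Fz_{k-1},z_k)\leq C,
\end{equation}
with $C$ independent of $h$.
\end{lemma}

\begin{proof}
Let $f$ be real valued and $1$-Lipschitz for $d_h$. After subtracting a constant, $\|f\|_\infty\leq\varepsilon_h^{-1}$ and $\Lip_d(f)\leq h^{-1/2}$. Put $\bcal_0=\tcal_{t_0}\tcal_0^*$. By Lemma \ref{WP}(i),
\[
\bcal_0\tcal_0u=\tcal_{t_0}u+O(\varepsilon_h),\qquad \bcal_0^*\tcal_{t_0}u=\tcal_0u+O(\varepsilon_h),
\]
and by \eqref{COMM}, $\|[f,\bcal_0]\|=O(1)$. Therefore
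\begin{align*}
\langle f\tcal_{t_0}u,\tcal_{t_0}u\rangle&=\langle f\bcal_0\tcal_0u,\tcal_{t_0}u\rangle+O(1)\\
&=\langle f\tcal_0u,\bcal_0^*\tcal_{t_0}u\rangle+O(1)=\langle f\tcal_0u,\tcal_0u\rangle+O(1).
\end{align*}
By \eqref{EQUIV}, this says that
\[
\Big|\int f\circ F^{-1}\,dm_h-\int f\,dm_h\Big|\leq C .
\]
By Kantorovich--Rubinstein duality \cite[Chapter 5]{V09}, there is a random pair $(z_0,z_1)$, with both marginals $m_h$, such that $\E\,d_h(z_0,F^{-1}z_1)\leq C$. The map $F$ is Lipschitz for $d_h$, uniformly in $h$, so $\E\,d_h(Fz_0,z_1)\leq C$. Let $(z_k)$ be the stationary Markov chain with this two-step law.
\end{proof}

By \eqref{JUMP}, $d(Fz_{k-1},z_k)\to0$ in probability. Consequently, for each fixed $p$,
\begin{equation}\label{FDD}
(z_j)_{|j|\leq p}\ \text{ converges in law to }\ (F^jz)_{|j|\leq p},\quad\text{where $z$ has law $\mu$}.
\end{equation}

\subsection{The mass of $\Gamma^\pm_{h,N}$}

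\begin{proposition}\label{MASS}
For every $N\geq1$, with $\tau$ running over the positive integers,
\[
\liminf_{\tau\to\infty}\ \liminf_{h\to0}\ \int\big(\chi\one_{\Gamma^\pm_{h,N}}\big)\circ F^{\mp\tau}\,dm_h\ \geq\ \int_{K^\pm}\chi\,d\mu .
\]
\end{proposition}

\begin{proof}
We begin with the upper sign. Fix $N$ and $\tau$. With $(z_k)$ as in Lemma \ref{CHAIN}, put
\[
S_k=\sum_{0\leq i<k}\chi(z_i),\qquad L_k=e^{S_k},\qquad y=F^{-\tau}z_\tau .
\]
The integral in the statement equals $\E[\chi(y)\one_{\Gamma^+_{h,N}}(y)]$. Since $\tau$ is fixed, \eqref{FDD} shows that
\begin{equation}\label{START}
\chi(y)-\chi(z_0)\to0,\qquad \Lambda^+_\tau(y)/L_\tau\to1
\end{equation}
in probability as $h\to0$.

\medskip\noindent\emph{Step 1: the orbit of $y$ follows the chain.}
Let $k^*$ be the first $k$ with $\sqrt h\,L_k\geq4N$. For small $h$ we have $\tau<k^*\leq C\log(1/h)$ and $\sqrt h\,L_{k^*}\leq CN$. By \eqref{JUMP}, the probability that $d_h(Fz_{j-1},z_j)=\varepsilon_h^{-1}$ for some $1\leq j\leq C\log(1/h)$ is $O(\varepsilon_h\log(1/h))=o(1)$. Outside this event,
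\[
L_{k^*}\sum_{\tau<j\leq k^*}\frac{d(Fz_{j-1},z_j)}{L_j}\leq CN\sum_{j>\tau}2^{-j}\,d_h(Fz_{j-1},z_j).
\]
The right side has expectation $O(N2^{-\tau})$. By Markov's inequality, the left side is at most $\min(\delta_0,\rho/4)$ outside an event of probability $O(N2^{-\tau})+o(1)$.

Apply Lemma \ref{TRACK} to the point $F^\tau y=z_\tau$ and the sequence $z_\tau,\dots,z_{k^*}$, and use \eqref{START}. We conclude that, with probability $1-O(N2^{-\tau})-o(1)$,
\begin{equation}\label{FOLLOW}
d(F^ky,z_k)\leq\rho/2,\qquad \tfrac13\leq\Lambda_k^+(y)/L_k\leq3,\qquad \tau\leq k\leq k^* .
\end{equation}

\medskip\noindent\emph{Step 2: the chain at the Ehrenfest time.}
Consider the special flow over the shift with roof function $\chi(z_0)$. It acts on pairs $((z_k),s)$ with $0\leq s<\chi(z_0)$, and it preserves the finite measure $\hat\PP=\PP\otimes ds$. Let $\sigma=\frac12\log(1/h)$, and define the index $q$ by
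\[
S_q\leq s+\sigma<S_{q+1}.
\]
The time-$\sigma$ map of the special flow shifts the sequence by $q$. Hence, for every fixed $p$,
\begin{equation}\label{SPECIAL}
\hat\PP\Big\{\max_{|j|\leq p}d(z_{q+j},K^+)<\frac\rho2\Big\}
=\E\Big[\chi(z_0)\,\one\Big\{\max_{|j|\leq p}d(z_j,K^+)<\frac\rho2\Big\}\Big].
\end{equation}
The function in the last expectation is non-negative and lower semicontinuous. By \eqref{FDD} and the invariance of $K^+$, the right side is at least $\int_{K^+}\chi\,d\mu-o(1)$.

\medskip\noindent\emph{Step 3: conclusion for the upper sign.}
Suppose that \eqref{FOLLOW} holds and that $N^{-1}\leq\sqrt h\,\Lambda^+_k(y)\leq N$. For small $h$ we have $k\geq\tau$. We also have $k<k^*$, since $\sqrt h\,\Lambda^+_{k^*}(y)>N$. Thus $|S_k-\sigma|\leq\log3N$.

Now $|S_q-\sigma|\leq\max\chi$, and the increments of $S_k$ are at least $\log2$. Therefore $|k-q|\leq p$, for an integer $p$ independent of $h$ and $\tau$. On the event in \eqref{SPECIAL} with this $p$, it follows from \eqref{FOLLOW} that $d(F^ky,K^+)\leq\rho$.

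So this event and \eqref{FOLLOW} together imply $y\in\Gamma^+_{h,N}$. Using \eqref{START},
\[
\E\big[\chi(y)\one_{\Gamma^+_{h,N}}(y)\big]=\hat\PP\{y\in\Gamma^+_{h,N}\}+o(1)\geq\int_{K^+}\chi\,d\mu-O(N2^{-\tau})-o(1).
\]

\medskip\noindent\emph{Step 4: the lower sign.}
The time-reversed argument proves the assertion with $\chi\circ F^{-1}$ in place of $\chi$. These two functions have the same integral over $K^-$. Put $N_1=Ne^{\max\chi}$. Since $\Lambda^-_{k+1}(Fz)=e^{\chi(z)}\Lambda_k^-(z)$, the condition $Fz\in\Gamma^-_{h,N_1}$ implies $z\in\Gamma^-_{h,N}$. Thus
\[
\big(\chi\one_{\Gamma^-_{h,N}}\big)\circ F^\tau\ \geq\ \big((\chi\circ F^{-1})\one_{\Gamma^-_{h,N_1}}\big)\circ F^{\tau+1},
\]
and the assertion follows.
\end{proof}

\section{Almost orthogonality using a model operator}

Let $Q^\pm$ denote multiplication by $\one_{\Gamma^\pm_{h,N}}$ on $L^2(\Sigma)$, and put
\[
\bcal=\tcal_{\tau t_0}\tcal_{-\tau t_0}^* .
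\]
This section is devoted to the following estimate.

\begin{proposition}\label{ORTH}
There are $C,b>0$ such that for all $N\geq C_1$ and $\tau\geq1$,
\[
\limsup_{h\to0}\|Q^+\bcal Q^-\|\leq C\big(N^{-b}+N2^{-\tau}\big).
\]
\end{proposition}

\subsection{The fractal uncertainty principle}

We use the theorem of Bourgain--Dyatlov \cite{BD18}, in the form for possibly unbounded porous sets given in \cite[Section 2]{DJN22}. After rescaling, with $\delta^2$ as the semiclassical parameter, it reads as follows.

\begin{theorem}[\cite{BD18,DJN22}]\label{FUP}
For each $\nu\in(0,1)$ there are $C,b>0$ with the following property. If $0<\delta\leq1$ and the Borel sets $A,B\subset\R$ are $\nu$-porous on scales $\delta$ to $\delta^{-1}$, then
\[
\|\one_A(y)\,\one_B(D_y)\|_{L^2(\R)\to L^2(\R)}\leq C\delta^b,\qquad D_y=-i\partial_y .
\]
\end{theorem}

\subsection{The model operator}

Fix $z\in\Sigma$ and put $\psi^\pm=\psi_z^{\pm\tau t_0}$. Define the isometries
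\[
V_\pm:L^2(\R^n)\to L^2(\R^{2n}),\qquad V_\pm f(w)=(2\pi)^{-n/2}\langle f,\varrho(w)\psi^\pm\rangle .
\]

\begin{lemma}\label{MODEL}
Let $0<\delta\leq1$, and let $A^\pm\subset\R$ be $\nu$-porous on scales $\delta$ to $\delta^{-1}$. Then
\[
\big\|\one_{\overline{A^+}}(x_1)\,V_+V_-^*\,\one_{\overline{A^-}}(\xi_1)\big\|\leq C\big(\delta^b+\delta^{-1}2^{-\tau}\big),
\]
where $C,b>0$ are independent of $z,\tau,\delta$.
\end{lemma}

\begin{proof}
The splitting is invariant and orthogonal, so
\[
2^\tau|x_1(w)|\leq C|DF_z^\tau w|_S,\qquad 2^\tau|\xi_1(w)|\leq C|DF_z^{-\tau}w|_S .
\]
The position and momentum distributions of a state are the marginals of its Wigner function. Hence the first position coordinate $Z$ of $\psi^+$ has $\E Z^2\leq C4^{-\tau}$. The same bound holds for the first momentum coordinate of $\psi^-$.

Let $\tilde A^\pm$ be the open $\nu\delta/4$-neighborhood of $A^\pm$. It is $\nu/3$-porous on scales $\delta$ to $\delta^{-1}$. By Plancherel's theorem in $\xi$,
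\[
\|\one_{\overline{A^+}}(x_1)V_+f\|^2=\int_{\R^n}|f(y)|^2\ \PP\{y_1-Z\in\overline{A^+}\}\,dy .
\]
For $y_1\notin\tilde A^+$, Chebyshev's inequality bounds this probability by $C\delta^{-2}4^{-\tau}$. Therefore
\[
\big\|\one_{\overline{A^+}}(x_1)V_+\big(1-\one_{\tilde A^+}(y_1)\big)\big\|\leq C\delta^{-1}2^{-\tau}.
\]
The same argument on the Fourier side gives
\[
\big\|\one_{\overline{A^-}}(\xi_1)V_-\big(1-\one_{\tilde A^-}(D_{y_1})\big)\big\|\leq C\delta^{-1}2^{-\tau}.
\]
Up to these two errors, the norm in the lemma is at most $\|\one_{\tilde A^+}(y_1)\one_{\tilde A^-}(D_{y_1})\|$. This operator acts in the first variable only, so Theorem \ref{FUP} applies.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{ORTH}}

\begin{proof}
Put $\acal=Q^+\bcal Q^-$. Fix $R\geq1$ and let $r=R\sqrt h$. Take a maximal $r$-separated set $\{\zeta_i\}\subset\Sigma$ and a Borel partition of $\Sigma$ into sets $P_i\subset B(\zeta_i,r)$. The balls $B_i=B(\zeta_i,2r)$ have overlap at most a constant $C_2$ depending only on $(\Sigma,d)$.

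The kernel of $\acal-\sum_i\one_{B_i}\acal\one_{P_i}$ is supported where $d(z,z')\geq r$. By Lemma \ref{WP}(ii) and Schur's test, this operator has norm at most $C_\tau R^{-1}$. Moreover,
\[
\Big\|\sum_i\one_{B_i}\acal\one_{P_i}f\Big\|^2\leq C_2\sum_i\|\one_{B_i}\acal\one_{P_i}f\|^2 .
\]
It follows that
\begin{equation}\label{LOCAL}
\|\acal\|\leq C_2^{1/2}\max_i\|\one_{B_i}\acal\one_{B_i}\|+C_\tau R^{-1}.
\end{equation}

On $B_i$ we change variables by $z=\kappa_{\zeta_i}(\sqrt h\,w)$. Then $|w|\leq CR$ and $dz=h^n(1+o(1))\,dw$. By Lemma \ref{WP}(iii), up to unimodular factors in $w$ and in $w'$, the rescaled kernel of $\bcal$ differs by $o(1)$ from
\[
(2\pi)^{-n}\langle\varrho(w')\psi^-,\varrho(w)\psi^+\rangle,
\]
uniformly in $i$. This is the kernel of $V_+V_-^*$. Since the domain is bounded, the error is also $o(1)$ in operator norm.

In these variables, $\Gamma^+_{h,N}\cap B_i$ lies in $\{x_1\in A^+\}$ and $\Gamma^-_{h,N}\cap B_i$ lies in $\{\xi_1\in A^-\}$. Here $A^\pm$ are the sets of Proposition \ref{POROUS}, with center $\zeta_i$ and radius $CR$. Lemma \ref{MODEL} with $\delta=C_1/N$ gives
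\[
\max_i\|\one_{B_i}\acal\one_{B_i}\|\leq C\big(N^{-b}+N2^{-\tau}\big)+o(1),
\]
with $C$ and $b$ independent of $N,\tau,R$. Insert this in \eqref{LOCAL}, let $h\to0$, and then let $R\to\infty$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollaries \ref{CONTROL} and \ref{CH}}

\subsection{Completion of the proof of Theorem \ref{main}}

\begin{proof}
Fix $N\geq C_1$ and $\tau\geq1$. Put
\[
\Psi^\pm=\sqrt\chi\;\tcal_{\pm\tau t_0}u,\qquad a_\pm=\|Q^\pm\Psi^\pm\|,\qquad \bar\chi=\int\chi\,d\mu .
\]
By \eqref{EQUIV} and the invariance of $\mu$, as $h\to0$,
\begin{equation}\label{NORMS}
\|\Psi^\pm\|^2=\bar\chi+o(1),\qquad a_\pm^2=\int\big(\chi\one_{\Gamma^\pm_{h,N}}\big)\circ F^{\mp\tau}\,dm_h+o(1).
\end{equation}
Lemma \ref{WP}(i) gives $\|\bcal\|\leq1+o(1)$ and $\bcal\,\tcal_{-\tau t_0}u=\tcal_{\tau t_0}u+o(1)$. Since $\sqrt\chi$ is H\"older continuous, \eqref{COMM} yields
\[
\Psi^+=\bcal\Psi^-+o(1).
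\]

Write $\Psi^-=Q^-\Psi^-+(1-Q^-)\Psi^-$, and let $\theta=\|Q^+\bcal Q^-\|$. Then
\[
a_+\leq\theta a_-+\big(\|\Psi^-\|^2-a_-^2\big)^{1/2}+o(1).
\]
Squaring and using \eqref{NORMS},
\[
a_+^2+a_-^2\leq(1+\theta)^2\,\bar\chi+o(1).
\]
Let $h\to0$ and then $\tau\to\infty$. By Propositions \ref{MASS} and \ref{ORTH},
\[
\int_{K^+}\chi\,d\mu+\int_{K^-}\chi\,d\mu\leq(1+CN^{-b})^2\,\bar\chi .
\]
Finally let $N\to\infty$. In view of \eqref{WEIGHT}, this proves \eqref{MAINEQ}.

The bound $\frac12$ follows by taking $K^+=K^-$. The support of $\mu$ is closed, invariant and of full $\hat\mu$-measure, so it must contain a fast leaf.
\end{proof}

\subsection{Proof of Corollary \ref{CONTROL}}

\begin{proof}
The involution $(x,\xi)\mapsto(x,-\xi)$ conjugates $G^t$ to $G^{-t}$. It therefore exchanges $W^+$ and $W^-$, and it preserves $K_\Omega$. So $K_\Omega$ contains no leaf of either foliation.

Suppose that \eqref{CONTROLEQ} fails for every $C$ and $\lambda_0$. Then there is a sequence \eqref{QM} with $\|u_j\|_{L^2(\Omega)}\to0$. A quantum limit $\mu$ of a subsequence gives no mass to the covectors over $\Omega$. By invariance, $\mu(K_\Omega)=1$. This contradicts the bound $\hat\mu(K_\Omega)\leq\frac12$ of Theorem \ref{main}.

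The lower bound for eigenfunctions with $\lambda\geq\lambda_0$ is a special case of \eqref{CONTROLEQ}. For the finitely many remaining eigenspaces it follows from unique continuation and finite dimensionality.
\end{proof}

\subsection{Proof of Corollary \ref{CH}}

We use the following consequence of Ratner's theorem, proved in \cite{ADM}. On a closed complex hyperbolic manifold, every non-empty closed $G^t$-invariant union of $W^+$-leaves contains $S^*H$, for some compact immersed totally geodesic complex submanifold $H$ of positive dimension.

\begin{proof}
Suppose that $K_\Omega(g_0)$ contains a leaf of $W^+$. The closure of its flow-out is contained in $K_\Omega(g_0)$, and by the result just quoted it contains some $S^*H$. This is impossible, since $H$ meets $\Omega$.

By Section \ref{EXAMPLES}, every metric $C^2$ close to $g_0$ has a dominant direction. Suppose that $g_i\to g_0$ in $C^2$ and that each $K_\Omega(g_i)$ contains a complete leaf of $W^+(g_i)$. Identify the cosphere bundles by radial projection. The line fields $E^+(g_i)$ converge uniformly to $E^+(g_0)$. Hence a subsequence of these leaves, parametrized by arc length, converges locally uniformly to a complete leaf of $W^+(g_0)$.

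The flows converge on bounded time intervals, and $M\setminus\Omega$ is closed. The limit leaf therefore lies in $K_\Omega(g_0)$, a contradiction. Thus Corollary \ref{CONTROL} applies to every smooth metric in a $C^2$ neighborhood of $g_0$.
\end{proof}

\section{Appendix}

\subsection{Wave packets for bounded times}

For $z=(x,\xi)$ and $f\in\scal(T_xM)$, put
\[
I_zf(\exp_xv)=h^{-n/4}\beta(|v|)f(v/\sqrt h)\,e^{i\langle\xi,v\rangle/h}.
\]
Thus $e_z=I_zf_0$, where $f_0$ is the standard unit Gaussian, and $\langle I_zf,I_zf'\rangle=\langle f,f'\rangle+o(1)$. We identify $T_z(T^*M)$ with $T_xM\oplus T^*_xM$ by the Levi-Civita connection.

We recall three standard facts \cite{CR97,PU95,WZ01,Z12}. They hold uniformly for $z$ in a compact subset of $T^*M\setminus0$ and $f$ in a bounded subset of $\scal$.

\begin{enumerate}
\item[(a)] For $a\in C_0^\infty(T^*M)$, in operator norm on $L^2(M)$,
\[
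(2\pi h)^{-n}\int a(z)\langle\,\cdot\,,e_z\rangle\,e_z\,dz=\Op_h(a)+O(h^{1/2}).
\]
\item[(b)] If $A$ is a compactly microlocalized semiclassical pseudo-differential operator with principal symbol $a$, then $(A-a(z))I_zf=\sqrt h\,I_zf'+O_{L^2}(h^\infty)$, with $f'$ bounded in $\scal$.
\item[(c)] For fixed $t$, $U(t)I_zf=c\,I_{G^tz}\mathcal M(DG^t_z)f+o_{L^2}(1)$, where $|c|=1$ and $\mathcal M$ denotes the metaplectic operator.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{WP}]
(i) The operator $\tcal_t$ is $\tcal_0U(t)$ followed by composition with the volume-preserving map $G^t$. Choose $a_0,a_1\in C_0^\infty(T^*M)$ with $0\leq a_0\leq\one_\Sigma\leq a_1\leq1$ and $a_0=1$ near $S^*M$.

Applying (a) to $a_1$ gives $\|\tcal_t\|^2\leq1+O(h^{1/2})$. For $u$ in the given spectral subspace, $U(t)u$ is microlocalized on $S^*M$, so applying (a) to $a_0$ gives $\|\tcal_tu\|^2\geq(1-O(h^{1/2}))\|u\|^2$. Hence
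\[
\|\tcal_t^*\tcal_tu-u\|^2=\|\tcal_t^*\tcal_tu\|^2-2\|\tcal_tu\|^2+\|u\|^2\leq Ch^{1/2}\|u\|^2 .
\]
The weak convergence also follows from (a).

(ii) Let $a\in C_0^\infty(T^*M\setminus0)$ be real, and let $A$ be a self-adjoint quantization of $a$. By (b) and Egorov's theorem, $\|(A-a(z))^ke^t_z\|\leq C_{k,t}h^{k/2}$ for every $k$. Write
\[
a(z)-a(z')=(A-a(z'))-(A-a(z))
\]
and expand the $k$th power. This gives
\[
|a(z)-a(z')|^k\,|\langle e^s_{z'},e^t_z\rangle|\leq C_{k,s,t}h^{k/2}.
\]
Now take $k=2n+2$, and let $a$ run over the coordinates of an embedding of $\Sigma$ in a Euclidean space.

(iii) By (c), $e^t_z=c\,I_z\psi^t_z+o(1)$ with $\psi^t_z=\mathcal M(DG_z^t)^{-1}f_0$. This Gaussian has the stated Wigner function, and it depends continuously on $z$ up to a phase. Expanding the phase of $I_{z'}$, for $z'=\kappa_z(\sqrt h\,w)$, in normal coordinates centered at the base point of $z$, we get
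\[
e^t_{\kappa_z(\sqrt hw)}=c_t(w)\,I_z\varrho(w)\psi^t_z+o_{L^2}(1),\qquad |w|\leq R .
\]
Taking inner products proves the claim in the coordinates given by the connection. A linear symplectic change of coordinates is implemented by a metaplectic unitary, and so leaves the inner products unchanged.
\end{proof}

\end{document}
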